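\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{question}{Question}[section]
\newtheorem{remark}[question]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\W}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Rough singular integrals near $L^1$]{Rough Singular Integrals near $L^1$: Beyond the Method of Rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Rough singular integral, weak type estimate, method of rotations, Stein's conjecture, Grafakos--Stefanov condition}
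\subjclass[2020]{Primary 42B20, 42B25}

\begin{abstract}
For an odd integrable kernel $\Omega$, the method of rotations shows that the singular integral $T_\Omega$ is of weak type $L\log L$, and it was recently found that weak type $(1,1)$ can fail. We prove that in the plane every such operator is of weak type $L(\log L)^\beta$ for all $\beta>1/2$. We also obtain a sharp substitute for Stein's conjecture on $H^1$ kernels. If $\Omega$ is a sum of $L$ Littlewood--Paley blocks $\Omega_k$ on the circle, then
$$\|T_\Omega\|_{L^1\to L^{1,\infty}}\lesssim\sqrt{\log(L+1)}\sum_k\|\Omega_k\|_1,$$
which matches the lower bound of Lai and Mi. Both results rest on a Calder\'on--Zygmund type decomposition that treats many geometries with one exceptional set. Finally, we show in every dimension that the conditions of Grafakos and Stefanov do not imply weak type $(1,1)$, even for odd kernels in $H^1$.
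\end{abstract}
\maketitle

\section{Introduction}

Let $d\ge2$, let $\Omega\in L^1(\Sp^{d-1})$ have mean zero, and put
$$T_{\varepsilon,\Omega}f(x)=\int_{|y|>\varepsilon}\frac{\Omega(y/|y|)}{|y|^d}f(x-y)\,dy,\qquad T_\Omega f=\lim_{\varepsilon\to0}T_{\varepsilon,\Omega}f.$$
Calder\'on and Zygmund \cite{CZ} proved that $T_\Omega$ is bounded on $L^p$, $1<p<\infty$, when the even part of $\Omega$ lies in $L\log L$. The odd part need only be integrable. Connett \cite{Con} and Ricci and Weiss \cite{RW} showed that $\Omega\in H^1(\Sp^{d-1})$ is also sufficient.

At $p=1$ the theory is well developed when the whole kernel lies in $L\log L$. After work of Christ \cite{Ch}, Hofmann \cite{Ho}, and Christ and Rubio de Francia \cite{CR}, Seeger \cite{See} proved weak type $(1,1)$ in all dimensions. Lai \cite{Lai} treated the maximal truncations, and Bhojak and Shrivastava \cite{BS} the jump and variation operators. Weighted estimates of this kind for bounded kernels are due to T.~Chen, Liu and Wang \cite{CLW}, whose paper is our starting point. They recall Stein's conjecture that $\Omega\in H^1(\Sp^{d-1})$ should suffice for weak type $(1,1)$.

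That conjecture has since been disproved. Lai and Mi \cite{LM} found even and odd counterexamples, and Zheng and Jiang \cite{ZJ} found an odd one that also lies in $L(\log\log L)^\beta$ for every $\beta<1/2$. Y.~Chen, Ji and Wang \cite{CJW} showed that the rough maximal operator can fail to be of weak type $(1,1)$ for integrable kernels, although in the plane it is of weak type for kernels in $L(\log L)^{1/2}$.

Thus, for a general odd integrable kernel, one must assume more than $f\in L^1$. As far as we know, the best available estimate is still the one given by the method of rotations of \cite{CZ}.

\begin{thmA}
Let $\Omega$ be odd with $\|\Omega\|_{L^1(\Sp^{d-1})}\le1$. For all $\varepsilon,\alpha>0$,
$$|\{|T_{\varepsilon,\Omega}f|>\alpha\}|\lesssim\int_{\R^d}\frac{|f|}{\alpha}\log\Big(e+\frac{|f|}{\alpha}\Big).$$
\end{thmA}

\begin{question}
Is $L\log L$ the correct endpoint space for odd integrable kernels?
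\end{question}

Our main result shows that in the plane it is not. Put
$$\Phi(t)=t\,\big(\log(e+t)\big)^{1/2}\big(\log\log(e^e+t)\big)^2.$$

\begin{theorem}\label{T1}
Let $\Omega$ be odd with $\|\Omega\|_{L^1(\Sp^1)}\le1$. There is an absolute constant $C$ such that for all $\varepsilon,\alpha>0$,
\begin{equation}\label{main}
|\{x\in\R^2:|T_{\varepsilon,\Omega}f(x)|>\alpha\}|\le C\int_{\R^2}\Phi\Big(\frac{|f|}{\alpha}\Big).
\end{equation}
If $\int\Phi(|f|)<\infty$, then $T_{\varepsilon,\Omega}f$ converges in measure as $\varepsilon\to0$, and the limit also satisfies \eqref{main}. In particular, $T_\Omega$ is of weak type $L(\log L)^\beta$ for every $\beta>1/2$.
\end{theorem}

\begin{remark}
Apply \cite{Lai} to the even part. Then Theorem \ref{T1} extends, with a constant depending on $\Omega$, to every planar kernel satisfying the original hypotheses of Calder\'on and Zygmund.
\end{remark}

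Our second aim is to measure by how much Stein's conjecture fails. Write
$$\W(\Omega)=\sup\{\|T_\Omega f\|_{1,\infty}:f\in C_c^\infty,\ \|f\|_1\le1\}.$$
We identify $\Sp^1$ with $\R/2\pi\Z$. For $w\in L^1[-1,1]$ let $\Omega_w$ be the odd kernel that equals $w(\tan\theta)\sec^2\theta$ for $|\theta|<\pi/2$. In this notation, the planar odd case of \cite[Theorem 1.2 and (2.4)]{LM} reads as follows.

\begin{thmB}[\cite{LM}]
There is a real $\rho\in C_c^\infty(-3,3)$ with $\int\rho=0$ and $\|\rho\|_1=1$ that has the following property. For every $N=2^m\ge2$ there are $\delta_1,\dots,\delta_N\in(0,1/3)$ such that
$$w(s)=\frac1N\sum_{l=1}^N\frac1{\delta_l}\rho\Big(\frac{s}{\delta_l}\Big)\qquad\text{satisfies}\qquad\W(\Omega_w)\gtrsim\sqrt{\log N}.$$
\end{thmB}

In the positive direction, Stefanov \cite{Stef} proved the planar conjecture for sums of atoms of a single scale. Adding $N$ scales in weak $L^1$ then costs a factor $\log N$. Zheng and Jiang \cite[Lemma 2.4]{ZJ} obtained $\sqrt{\log N}$ for one family of concentric atoms.

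\begin{question}
What is the true cost of $N$ scales when the positions and the sizes of the pieces are arbitrary?
\end{question}

We answer this for the Littlewood--Paley decomposition. A \emph{block of order} $k\ge0$ is a trigonometric polynomial with frequencies in $2^{k-1}<|n|<2^{k+1}$. No parity is assumed.

\begin{theorem}\label{T2}
Let $\Omega=\sum_k\Omega_k$ on $\Sp^1$, where $\Omega_k$ is a block of order $k$.

{\rm(i)} If at most $L$ of the blocks are nonzero, then
$$\W(\Omega)\lesssim\sqrt{\log(L+1)}\sum_k\|\Omega_k\|_1.$$
The order of growth in $L$ is best possible.

{\rm(ii)} If $\sum_k(\log(k+2))^\beta\|\Omega_k\|_1<\infty$ for some $\beta>1/2$, then $T_\Omega$ is of weak type $(1,1)$. This is false for every $\beta<1/2$.
\end{theorem}

A third classical sufficient condition for $L^p$ bounds is that of Grafakos and Stefanov \cite{GS},
\begin{equation}\label{GS}
\sup_{|\xi|=1}\int_{\Sp^{d-1}}|\Omega(\theta)|\Big(\log\frac1{|\langle\theta,\xi\rangle|}\Big)^{a}d\sigma(\theta)<\infty\qquad\text{for all }a>1.
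\end{equation}
It prevents $\Omega$ from concentrating on very small caps, as the known counterexamples do. To our knowledge, it has not been decided whether \eqref{GS} implies weak type $(1,1)$. We show that it does not, even with a power in place of the logarithm.

\begin{theorem}\label{T3}
For every $d\ge2$ there is a real odd $\Omega\in H^1(\Sp^{d-1})$ such that
\begin{equation}\label{power}
\sup_{|\xi|=1}\int_{\Sp^{d-1}}|\Omega(\theta)|\,|\langle\theta,\xi\rangle|^{-\gamma}d\sigma(\theta)<\infty\qquad\text{for all }0<\gamma<1/2,
\end{equation}
and $T_\Omega$ is not of weak type $(1,1)$.
\end{theorem}

\begin{remark}
Our positive results are planar, and they do not cover maximal truncations, jumps or variation. By Theorem B, one cannot replace $\Phi(t)$ by $t$ in \eqref{main}, but we do not claim that the exponent $1/2$ in Theorem \ref{T1} is optimal. Nor do we determine the largest Orlicz class of odd kernels that gives weak type $(1,1)$.
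\end{remark}

The proofs of Theorems \ref{T1} and \ref{T2} have two ingredients.

$\bullet$ We write $T_\Omega$ as a sum of operators, each with its own geometry, and move the mass of all their inputs at once under one common ceiling (Lemma \ref{sand}). This produces a single exceptional set, which never has to be enlarged. The procedure is a version with several species of the divisible sandpile of Levine and Peres \cite{LP}. Its continuous analogue with one species was used for weak type estimates by Ouyang, Spector and Stockdale \cite{OSS}. A dual argument of similar effect, based on a fixed point theorem, appears in \cite[Lemma 2.4]{ZJ}.

$\bullet$ What remains is an $L^2$ estimate for inputs whose sum is bounded. We expand the square and treat each cross term partly by $H^1$--$BMO$ duality and partly by the orthogonality of sectors. For Theorem \ref{T1} this estimate is dual to a weak $L^2$ bound for the maximal Hilbert transform in $M$ directions. The Rademacher--Menshov argument gives a factor $\log M$ there (see \cite{De}), which would only recover Theorem A. We need, and prove, essentially its square root. Compare the lower bound of Karagulyan \cite{Kar}.

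Section \ref{S2} contains the decomposition and the two $L^2$ estimates. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections \ref{S3}, \ref{S4} and \ref{S5}.

\medskip
{\bf Notation.} In the plane, $X\lesssim Y$ means $X\le CY$ with an absolute constant. We put $\|F\|_{1,\infty}=\sup_{\alpha>0}\alpha|\{|F|>\alpha\}|$ and $\widehat f(\xi)=\int f(x)e^{-2\pi i\langle x,\xi\rangle}dx$. The Hilbert transform $H_v$ along a vector $v\ne0$ has symbol $-i\sgn\langle\xi,v\rangle$. We write $e_\theta=(\cos\theta,\sin\theta)$ and $H_\theta=H_{e_\theta}$.

\section{Preliminaries}\label{S2}

\subsection{Sums and limits in weak $L^1$}

We use the summation lemma of Stein and N.~Weiss \cite{SW} in the form given by Kalton \cite{Kal}:
\begin{equation}\label{SW}
\Big\|\sum_{n\ge1}F_n\Big\|_{1,\infty}\lesssim\sum_{n\ge1}\log(n+1)\|F_n\|_{1,\infty}.
\end{equation}
For $f\in C_c^\infty$, polar coordinates and the mean zero condition give $\|T_\Omega f\|_\infty\le C_f\|\Omega\|_1$. Hence, by Fatou's lemma, $\W$ is lower semicontinuous under convergence in $L^1$ of the sphere.

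\subsection{A simultaneous Calder\'on--Zygmund decomposition}

\begin{lemma}\label{sand}
Let $j$ range over a finite set. Let $T_j$ be bounded linear operators on $L^2(\R^d)$. Let $P_j$ be convolutions with probability measures such that $\|P_j^nf\|_2\to0$ as $n\to\infty$ for every $f\in L^2$. Suppose that for some $K>0$,
\begin{align}
|T_j(v-P_jv)|&\le K\,P_jv\quad\text{a.e.}&&\text{if }0\le v\in L^1\cap L^2,\label{Ha}\\
\Big\|\sum_jT_jg_j\Big\|_2^2&\le K^2\sum_j\|g_j\|_1&&\text{if }g_j\in L^1\text{ and }\sum_j|g_j|\le1.\label{Hb}
\end{align}
Then $\|\sum_jT_jf_j\|_{1,\infty}\lesssim K\sum_j\|f_j\|_1$ for all $f_j\in L^1\cap L^2$.
\end{lemma}

\begin{proof}
After splitting each $f_j$ into four parts, we may assume $f_j\ge0$. Let $\sigma=\sum_j\|f_j\|_1$, fix $\alpha>0$, and put $\lambda=\alpha/(3K)$.

At each step, every point absorbs as much of the arriving mass as the ceiling $\lambda$ allows, and the rest of species $j$ is moved by $P_j$. Formally, start from $a_j^0=f_j$ and $g_j^{-1}=0$, and for $n\ge0$ put
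$$r_n=\min\Big\{1,\frac{\lambda-\sum_jg_j^{n-1}}{\sum_ja_j^n}\Big\},\qquad g_j^n=g_j^{n-1}+r_na_j^n,\qquad a_j^{n+1}=P_j\big((1-r_n)a_j^n\big),$$
with $r_n=1$ where the denominator vanishes. By induction,
$$0\le r_n\le1,\qquad\sum_jg_j^n\le\lambda,\qquad0\le a_j^n\le P_j^nf_j,\qquad\|g_j^n\|_1+\|a_j^{n+1}\|_1=\|f_j\|_1.$$
Let $v_j^n=\sum_{m\le n}(1-r_m)a_j^m$. Computing $\sum_{m\le n+1}a_j^m$ in two ways gives
\begin{equation}\label{balance}
f_j+P_jv_j^n=g_j^n+v_j^n+a_j^{n+1}.
\end{equation}

The set $U_n=\{\sum_jg_j^n=\lambda\}$ has measure at most $\sigma/\lambda$. If $r_m(x)<1$ for some $m\le n$, then $x\in U_m\subset U_n$. Thus $v_j^n=0$ off $U_n$, and there \eqref{balance} yields $P_jv_j^n\le g_j^n+a_j^{n+1}$. Apply $T_j$ to \eqref{balance} and use \eqref{Ha}. Off $U_n$ we obtain
$$\Big|\sum_jT_jf_j\Big|\le\Big|\sum_jT_jg_j^n\Big|+K\lambda+\sum_j\big(|T_ja_j^{n+1}|+Ka_j^{n+1}\big).$$
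The middle term equals $\alpha/3$, and the last sum tends to zero in $L^2$. By \eqref{Hb}, the square of the $L^2$ norm of the first term is at most $K^2\lambda\sigma$. Chebyshev's inequality and the limit $n\to\infty$ give
$$\Big|\Big\{\Big|\sum_jT_jf_j\Big|>\alpha\Big\}\Big|\le\frac\sigma\lambda+\frac{9K^2\lambda\sigma}{\alpha^2}=\frac{6K\sigma}{\alpha}.\qedhere$$
\end{proof}

\subsection{A key estimate for directional Hilbert transforms}

For almost every $\xi\in\R^2$, the function $\theta\mapsto\langle\xi,e_\theta\rangle$ changes sign at exactly one point $\vartheta(\xi)\in(0,\pi)$. For $0\le\theta<\theta'<\pi$, the operator
$$\Pi_{\theta,\theta'}=\tfrac12(\mathrm{Id}+H_\theta H_{\theta'})$$
is therefore the Fourier projection onto the double sector $\{\theta<\vartheta(\xi)<\theta'\}$. The next lemma uses the splitting of Chang and R.~Fefferman \cite{CF2}.

\begin{lemma}\label{pair}
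Let $\Pi=\Pi_{\theta,\theta'}$ and $0<\eta\le1/2$. If $u\in L^1$, $b\in L^2$ and $|u|,|b|\le1$, then
$$|\langle u,\Pi b\rangle|\lesssim\log^2(1/\eta)\|u\|_1+\eta\|u\|_1^{1/2}\|\Pi b\|_2.$$
\end{lemma}

\begin{proof}
After a measure preserving linear change of variables, the two directions are the coordinate axes. Let $\psi_R=\psi_I\otimes\psi_J$ be the tensor Meyer wavelet basis, indexed by dyadic rectangles $R=I\times J$, and put
$$Sh=\Big(\sum_R|\langle h,\psi_R\rangle|^2\frac{\one_R}{|R|}\Big)^{1/2}.$$
We use two standard facts for $h\in L^2$:
\begin{equation}\label{product}
\|\Pi h\|_1\lesssim\|Sh\|_1,\qquad\|Sh\|_p\lesssim(p-1)^{-2}\|h\|_p\quad(1<p\le3/2).
\end{equation}
The first holds because $\|Sh\|_1$ is equivalent to the norm of product $H^1$, which the identity and the double Hilbert transform map into $L^1$ (see \cite{CF1,FL}). For the second, the maps sending each $\psi_I$ to plus or minus the Haar function of $I$ are unitary and uniformly of weak type $(1,1)$. Their $L^p(\R)$ norms are thus $O((p-1)^{-1})$. One applies them in each variable and averages over the signs.

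Put $\tau=\eta^3$ and $p=1+1/\log(1/\tau)$. Then $p\le3/2$ and $\tau^{1-p}=e$. Since $|u|\le1$ and $(p-1)^{-2(p-1)}\lesssim1$, we have
$$\|Su\|_p^p\lesssim\log^2(1/\eta)\|u\|_1.$$
Let $E=\{Su>\tau\}$. Let $u'$ be the part of the wavelet expansion of $u$ over the rectangles with $|R\cap E|>|R|/2$, and let $u''=u-u'$. By the strong maximal theorem, the union of these rectangles has measure $\lesssim|E|\le\tau^{-p}\|Su\|_p^p$. So \eqref{product} and H\"older's inequality give
$$\|\Pi u'\|_1\lesssim\|Su\|_p|E|^{1-1/p}\le e\|Su\|_p^p\lesssim\log^2(1/\eta)\|u\|_1.$$
Each of the other rectangles has at least half of its measure outside $E$. Hence
$$\|u''\|_2^2\le2\int_{E^c}(Su)^2\le2e\tau\|Su\|_p^p\lesssim\eta^2\|u\|_1.$$
It remains to write $\langle u,\Pi b\rangle=\langle\Pi u',b\rangle+\langle u'',\Pi b\rangle$.
\end{proof}

\begin{proposition}\label{P1}
Let $N\ge1$ and $0\le\theta_0<\dots<\theta_{2^N-1}<\pi$. If $g_j\in L^1(\R^2)$ and $\sum_j|g_j|\le1$, then
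$$\Big\|\sum_jH_{\theta_j}g_j\Big\|_2^2\lesssim N\log^2(N+1)\sum_j\|g_j\|_1.$$
\end{proposition}

\begin{proof}
Put $\sigma=\sum_j\|g_j\|_1$. For $0\le r\le N$, let $\mathcal J_r$ be the partition of the index set into $2^r$ consecutive intervals of equal length. For such an interval $J$ put
$$u_J=\sum_{j\in J}g_j,\qquad\theta_J=\theta_{\min J},\qquad H_J=H_{\theta_J},$$
and let $B_r=\sum_{J\in\mathcal J_r}H_Ju_J$. Then $\|B_0\|_2^2\le\sigma$, and we must estimate $B_N$.

Fix $r<N$. For $J\in\mathcal J_r$, let $J^+$ be its right half and $\Pi_J=\Pi_{\theta_J,\theta_{J^+}}$. These projections are mutually orthogonal. Since $H_{J^+}-H_J=-2H_J\Pi_J$,
\begin{equation}\label{increment}
B_{r+1}-B_r=-2\sum_{J\in\mathcal J_r}H_J\Pi_Ju_{J^+}.
\end{equation}
It follows that $\|B_{r+1}-B_r\|_2^2\le4\sigma$ for every $r$, and so $\|B_r\|_2\le2N\sigma^{1/2}$.

Let $J'\in\mathcal J_r$. On the range of $\Pi_J$ we have $H_{J'}=H_J$ if $\theta_{J'}\le\theta_J$, and $H_{J'}=-H_J$ otherwise. Therefore
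\begin{equation}\label{local}
\Pi_JB_r=H_J\Pi_Jb_J,\qquad b_J=\sum_{\theta_{J'}\le\theta_J}u_{J'}-\sum_{\theta_{J'}>\theta_J}u_{J'}.
\end{equation}
Here $|b_J|\le1$, and \eqref{local} also shows that $\sum_J\|\Pi_Jb_J\|_2^2\le\|B_r\|_2^2$. As $H_J$ is unitary, \eqref{increment}, \eqref{local}, Lemma \ref{pair} and the Cauchy--Schwarz inequality give
$$|\langle B_{r+1}-B_r,B_r\rangle|\le2\sum_{J\in\mathcal J_r}|\langle u_{J^+},\Pi_Jb_J\rangle|\lesssim\log^2(1/\eta)\,\sigma+\eta\,\sigma^{1/2}\|B_r\|_2.$$
With $\eta=1/(N+1)$ we get $\|B_{r+1}\|_2^2-\|B_r\|_2^2\lesssim\log^2(N+1)\,\sigma$. Now sum over $r$.
\end{proof}

\subsection{A key estimate for smooth sector multipliers}\label{sector}

For $k\ge0$, let $\mathcal I_k$ consist of the arcs $I$ of length $2^{-k-1}$ whose centers $\theta_I$ lie in $2\pi2^{-k-5}\Z$. The concentric doubles $2I$ have bounded overlap. We call $\mu$ \emph{adapted to} $I\in\mathcal I_k$ if it is supported in $I$ and $\|\mu^{(m)}\|_\infty\le2^{mk}$ for $0\le m\le10$. Let $T[\mu]$ denote the operator with symbol $\mu(\arg\xi)$, and put
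$$A_I\xi=\big(\langle\xi,e_{\theta_I}\rangle,\ 2^k\langle\xi,e_{\theta_I+\pi/2}\rangle\big).$$
If $\mu$ is adapted to $I$, then $\mu(\arg\xi)=\widetilde\mu(A_I\xi)$. Here $\widetilde\mu$ is homogeneous of degree zero, is supported in $\{|\zeta_2|\le\zeta_1\}$, and has uniformly bounded $C^{10}$ norm on the circle. So a linear change of variables depending only on $I$ turns $T[\mu]$ into a Calder\'on--Zygmund operator with uniform constants. We write $BMO_I$ for $BMO$ in these variables.

\begin{proposition}\label{P2}
Let $\Lambda$ be a set of $L$ nonnegative integers. For $I\in\bigcup_{k\in\Lambda}\mathcal I_k$, let $\mu_I$ be adapted to $I$ and let $g_I\in L^1(\R^2)$. If $\sum_I|g_I|\le1$, then
$$\Big\|\sum_IT[\mu_I]g_I\Big\|_2^2\lesssim\log(L+1)\sum_I\|g_I\|_1.$$
\end{proposition}

\begin{proof}
For $k\in\Lambda$ put $\sigma_k=\sum_{I\in\mathcal I_k}\|g_I\|_1$ and $G_k=\sum_{I\in\mathcal I_k}T[\mu_I]g_I$. Let $\sigma=\sum_k\sigma_k$. Bounded overlap gives $\|G_k\|_2^2\lesssim\sigma_k$. For $I\in\mathcal I_k$ put $h_I=T[\overline{\mu_I}]\sum_{l<k}G_l$. Then
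\begin{equation}\label{expand}
\Big\|\sum_kG_k\Big\|_2^2\lesssim\sigma+\sum_I|\langle g_I,h_I\rangle|,\qquad\sum_{I\in\mathcal I_k}\|h_I\|_2^2\lesssim\Big\|\sum_{l<k}G_l\Big\|_2^2\lesssim L\sigma.
\end{equation}

We claim that $\|h_I\|_{BMO_I}\lesssim1$. If $J\in\mathcal I_l$ with $l<k$, then $\overline{\mu_I}\mu_J$ is a bounded multiple of a function adapted to $I$. Let $\chi_I$ be a standard bump that equals one on $I$ and is supported in $2I$. A Fourier expansion on $2I$ gives
$$\overline{\mu_I}\mu_J=\sum_{n\in\Z}c_{J,n}\,\nu_n,\qquad\nu_n(\theta)=\chi_I(\theta)e^{2\pi in2^k(\theta-\theta_I)},\qquad|c_{J,n}|\lesssim(1+|n|)^{-10}.$$
Consequently $h_I=\sum_nT[\nu_n]\big(\sum_Jc_{J,n}g_J\big)$. The inner sum is $O((1+|n|)^{-10})$ pointwise. By the Mikhlin--H\"ormander theorem, $T[\nu_n]$ maps $L^\infty$ to $BMO_I$ with norm $O((1+|n|)^3)$. This proves the claim.

Let $\eta=(L+1)^{-2}$. In the variables attached to $I$, take the Calder\'on--Zygmund cubes $Q$ of $g_I$ at height $\eta$, and let $\widetilde g_I$ be the good part. Then $\eta|Q|\le\int_Q|g_I|$ and $\|\widetilde g_I\|_2^2\le4\eta\|g_I\|_1$. Since $|g_I|\le1$, the John--Nirenberg inequality gives, for every $t>0$,
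$$\Big|\int_Q(g_I-\widetilde g_I)\overline{h_I}\Big|\le\int_Q|g_I|\,|h_I-(h_I)_Q|\le t\int_Q|g_I|+Ce^{-ct}|Q|,$$
where $(h_I)_Q$ is the average of $h_I$ over $Q$. Choosing $e^{-ct}=\eta$ and summing over $Q$, we find
$$|\langle g_I,h_I\rangle|\lesssim\log(L+1)\|g_I\|_1+(\eta\|g_I\|_1)^{1/2}\|h_I\|_2.$$
By \eqref{expand} and the Cauchy--Schwarz inequality, the last terms sum to $\lesssim(\eta\sigma)^{1/2}(L^2\sigma)^{1/2}\le\sigma$.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S3}

By scaling we may take $\varepsilon=\alpha=1$, and we may assume $\Omega\ne0$. A line meets a ball $B$ in a set of length at most $\operatorname{diam}B$. Polar coordinates therefore show that the integral defining $T_{1,\Omega}f$ converges absolutely a.e.\ for $f\in L^1$, with $\int_B|T_{1,\Omega}f|\le\operatorname{diam}(B)\|f\|_1$. By truncating $f$, it is thus enough to prove \eqref{main} for bounded $f$ of compact support.

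\medskip
{\it Step 1: Finitely many directions.} Let $P_\theta$ and $Q_\theta=H_\theta P_\theta$ be the convolutions along $e_\theta$ with
$$p(t)=\frac1{\pi(1+t^2)},\qquad q(t)=\frac t{\pi(1+t^2)}.$$
We claim that for any $2^N$ distinct angles $\theta_j\in[0,\pi)$ and any $f\in L^1\cap L^2$,
\begin{equation}\label{finite}
\Big\|\sum_jc_jQ_{\theta_j}f\Big\|_{1,\infty}\lesssim\sqrt N\log(N+1)\sum_j|c_j|\,\|f\|_1.
\end{equation}
We apply Lemma \ref{sand} with $T_j=Q_{\theta_j}$, $P_j=P_{\theta_j}$ and $f_j=c_jf$. The symbol of $P_\theta$ is $e^{-2\pi|\langle\xi,e_\theta\rangle|}$, so $P_\theta^n\to0$ strongly on $L^2$. Condition \eqref{Ha} holds for any $K\ge1$, because
$$|q(t)-q*p(t)|=\frac{3|t|}{\pi(1+t^2)(4+t^2)}\le p(t).$$

To check \eqref{Hb}, note that $(1+|y|^2)^{-1}=\int_0^\infty e^{-s}e^{-s|y|^2}ds$ is the Fourier transform of a symmetric probability measure $\nu$ on $\R^2$. Since $q(t)=\frac1{\pi t}\big(1-\frac1{1+t^2}\big)$, we have
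$$Q_\theta=H_\theta-\int_{\R^2}E_\zeta H_\theta E_{-\zeta}\,d\nu(\zeta),\qquad E_\zeta g(x)=e^{2\pi i\langle\zeta,x\rangle}g(x).$$
The measure $\nu$ does not depend on $\theta$, and $E_\zeta$ preserves absolute values. Proposition \ref{P1} and Minkowski's inequality now give \eqref{Hb} with $K=C\sqrt N\log(N+1)$. This proves \eqref{finite}.

\medskip
{\it Step 2: Approximation of the kernel.} Since $\Omega$ is odd and $t^{-1}\one_{|t|>1}-\pi q(t)$ is integrable, $T_{1,\Omega}-\pi S$ is bounded on $L^1$ with norm $O(1)$, where
$$S=\int_0^\pi\Omega(\theta)Q_\theta\,d\theta.$$
As $\Phi(t)\ge t$, it suffices to prove \eqref{main} for $S$.

Put $h_n=2^{2^n}$. For $n\ge1$, divide $[0,\pi)$ into $h_n$ intervals $I_j=[\theta_j,\theta_{j+1})$ over which $|\Omega|$ has equal integrals, and put
$$S_n=\sum_j\Big(\int_{I_j}\Omega\Big)Q_{\theta_j}.$$
The symbol of $Q_\theta$ is $\widehat q(\langle\xi,e_\theta\rangle)$, where $\widehat q(s)=-i\sgn(s)e^{-2\pi|s|}$ has total variation $4$. The function $\theta\mapsto\langle\xi,e_\theta\rangle$ has at most two intervals of monotonicity in $[0,\pi)$. So, for each $\xi$, the oscillations of the symbol over the intervals $I_j$ sum to at most $8$. Together with \eqref{finite} for $N=2^n$, this gives
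\begin{equation}\label{approx}
\|S-S_n\|_{L^2\to L^2}\le\frac8{h_n},\qquad\|S_nf\|_{1,\infty}\lesssim n2^{n/2}\|f\|_1.
\end{equation}

\medskip
{\it Step 3: Summation.} Let $f_0=f\one_{\{|f|\le2\}}$ and $f_n=f\one_{\{h_{n-1}<|f|\le h_n\}}$ for $n\ge1$. Write $Sf=F_1+F_2$, where
$$F_1=\sum_{n\ge1}S_nf_n,\qquad F_2=Sf_0+\sum_{n\ge1}(S-S_n)f_n.$$
Since $\|f_n\|_2^2\le h_n\|f\|_1$ and $\|S\|_{L^2\to L^2}\le1$, the first estimate in \eqref{approx} gives $\|F_2\|_2^2\lesssim\|f\|_1$. By \eqref{SW} and the second estimate,
$$\|F_1\|_{1,\infty}\lesssim\sum_{n\ge1}2^{n/2}\,n\log(n+1)\|f_n\|_1\lesssim\int\Phi(|f|).$$
These two bounds prove \eqref{main}.

Finally, let $\int\Phi(|f|)<\infty$ and $f^m=f\one_{\{|f|\le m\}}\in L^2$. By \cite{CZ}, $T_{\varepsilon,\Omega}f^m$ converges in $L^2$ as $\varepsilon\to0$. Moreover $\int\Phi(|f-f^m|/\alpha)\to0$ as $m\to\infty$, for every $\alpha>0$. By \eqref{main}, the family $T_{\varepsilon,\Omega}f$ is Cauchy in measure, and Fatou's lemma passes \eqref{main} to the limit. \qed

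\section{Proof of Theorem \ref{T2}}\label{S4}

{\it Step 1: Decomposition of the symbol.} For $n\ne0$, the singular integral with angular part $e^{in\theta}$ has symbol $2\pi(-i)^{|n|}|n|^{-1}e^{in\arg\xi}$. On the frequencies of a block of order $k$, the sequence $(-i)^{|n|}/|n|$ agrees with a sum of two modulated smooth bumps of width $2^k$ and height $2^{-k}$. Hence $T_{\Omega_k}=T[m_k]$, where $m_k$ is a block of order $k$ with $\|m_k\|_1\lesssim2^{-k}\|\Omega_k\|_1$.

A smooth partition of unity subordinate to $\mathcal I_k$ gives $m_k=\sum_{I\in\mathcal I_k}c_I\mu_I$, with $\mu_I$ adapted to $I$ and
$$|c_I|\lesssim\sum_{j\le10}2^{-jk}\sup_I|m_k^{(j)}|\lesssim2^k\sum_{j\le11}2^{-jk}\int_I|m_k^{(j)}|.$$
By Bernstein's inequality,
\begin{equation}\label{coeff}
\sum_{I\in\mathcal I_k}|c_I|\lesssim\|\Omega_k\|_1.
\end{equation}

\medskip
{\it Step 2: The upper bounds.} Suppose that at most $L$ blocks are nonzero. Fix $\chi\in C_c^\infty(\{|\xi|<2\})$ with $0\le\chi\le1$ and $\chi(0)=1$, and let $V$ have symbol $\chi$. We apply Lemma \ref{sand} with $T_I=VT[\mu_I]$ and with the operator $P_I$ whose symbol is $e^{-|A_I\xi|}$. This is convolution with a linear image of the Poisson kernel, and its powers tend strongly to zero. Proposition \ref{P2} gives \eqref{Hb} with $K=C\sqrt{\log(L+1)}$.

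In the variable $\zeta=A_I\xi$, the symbol of $T_I(\mathrm{Id}-P_I)$ is
$$s(\zeta)=\chi(A_I^{-1}\zeta)\,\widetilde\mu_I(\zeta)\,(1-e^{-|\zeta|}).$$
It is supported in $|\zeta_2|\le\zeta_1\le2$. Since $\|A_I^{-1}\|\le1$, it satisfies $|\partial^\kappa s(\zeta)|\lesssim|\zeta|^{1-|\kappa|}$ for $|\kappa|\le10$. A dyadic decomposition in $|\zeta|$ bounds its inverse Fourier transform by
$$C\sum_{j\ge-3}2^{-3j}(1+2^{-j}|x|)^{-10}\lesssim(1+|x|)^{-3}.$$
The last function is comparable to the Poisson kernel, so \eqref{Ha} holds.

Lemma \ref{sand} with $f_I=c_If$ and \eqref{coeff} now yield the bound in (i) for $VT_\Omega$. By dilation, the same bound holds with $\chi(\xi/R)$ in place of $\chi(\xi)$. Letting $R\to\infty$ proves it for $T_\Omega$.

For (ii), group the blocks according to $2^{n-1}\le\log_2(k+2)<2^n$, $n\ge1$. Apply (i) to each group, and then use \eqref{SW} and lower semicontinuity. This gives
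$$\W(\Omega)\lesssim\sum_{n\ge1}2^{n/2}\log(n+1)\sum_{k\text{ in group }n}\|\Omega_k\|_1,$$
which is finite when $\beta>1/2$.

\medskip
{\it Step 3: Sharpness.} Let $\Delta_k$ be the smooth Littlewood--Paley projections on the circle. Suppose that $w(s)=\delta^{-1}\rho(s/\delta)$, with a fixed $\rho\in C_c^\infty(-3,3)$ of mean zero and $\delta<1/3$. Cancellation and smoothness give
\begin{equation}\label{atom}
\|\Delta_k\Omega_w\|_1\le C_\rho2^{-|k-k(\delta)|},\qquad k(\delta)=\lfloor\log_2(1/\delta)\rfloor.
\end{equation}
In the kernel of Theorem B, collect the pieces with $k-k(\delta_l)=r$. This writes the kernel as $\sum_{r\in\Z}\Omega^{(r)}$, where $\Omega^{(r)}$ is a sum of at most $N$ blocks whose $L^1$ norms add up to $O(2^{-|r|})$. If (i) holds with a factor $\phi(L)$, then \eqref{SW} and Theorem B force $\phi(N)\gtrsim\sqrt{\log N}$.

For (ii) we use the planar kernel of \cite[Theorem 1.1]{ZJ}, which has $\W(\Omega)=\infty$. By \cite[(3.1)--(3.5)]{ZJ}, it has the form $\sum_jjD_j^{-1/2}\Gamma_j$ with $D_j=2^{4\cdot2^j+6}$. Each $\Gamma_j$ is an average of kernels as in \eqref{atom}, with one fixed profile and $\log\log(1/\delta)\lesssim D_j\log D_j$. Hence, for $0\le\beta<1/2$,
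$$\sum_k(\log(k+2))^\beta\|\Delta_k\Omega\|_1\lesssim\sum_jjD_j^{-1/2}(D_j\log D_j)^\beta<\infty.$$
This completes the proof. \qed

\section{Proof of Theorem \ref{T3}}\label{S5}

Let $X$ be the Banach space of real odd kernels on $\Sp^1$ with
$$\|\Omega\|_X=\|\Omega\|_{H^1}+\sup_I\frac1{|I|^{1/2}\log(20/|I|)}\int_I|\Omega|<\infty,$$
where $I$ ranges over arcs. We show that $\W$ is unbounded on a bounded subset of $X$. The idea is to spread many small copies of the kernel in Theorem B over the circle, and to find one test function that serves all of them. We write points of $\R^2$ as $(t,x)$ and use the identity
$$T_{\Omega_w}=\pi\int H_{(1,s)}\,w(s)\,ds.$$

\medskip
{\it Step 1: A common test function.} Fix $A>0$. By Theorem B there is a function $w_0$ of the form given there such that $S_0=\int H_{(1,s)}w_0(s)\,ds$ has weak type norm greater than $A$. The symbol $m$ of $S_0$ is smooth away from the origin. It vanishes for $|\xi_1|\ge|\xi_2|$, since $w_0$ has mean zero and is supported in $(-1,1)$.

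By approximation in $L^1\cap L^2$, we can find $R\ge1$, $\lambda>0$, a function $F$ and a set $E\subset(-R,R)^2$ such that, with $G=S_0F$,
$$\widehat F\in C_c^\infty((-R,R)^2),\qquad\|F\|_1=1,\qquad|G|>\lambda\text{ on }E,\qquad\lambda|E|>A.$$
Below, $C_*$ denotes constants that depend only on these data. We have $|G(t,x)|\le C_*(1+t^2+x^2)^{-1}$.

Let $K$ be a large integer. We shall choose $\omega>2R$ and $Q>2R$ below. On the cylinder $\mathcal C=\R\times(\R/Q\Z)$, let $F^\sharp$ and $G^\sharp$ be the periodizations of $F$ and $G$ in $x$. Let $D$ be a de la Vall\'ee Poussin kernel of period one, with $\int_0^1|D|\le3$ and $\widehat D(l)=1$ for $|l|\le KQR$. Put
$$f(t,x)=D(\omega t)F^\sharp(t,x).$$
The norm $\|f\|_{L^1(\mathcal C)}$ is at most three times the upper Riemann sum, with mesh $1/\omega$, of $t\mapsto\|F(t,\cdot)\|_1$. We fix $\omega$, depending only on $F$ and $R$, so that this bound is at most $4$.

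For $0\le k<K$ put $s_k=k\omega Q$. Let $S_k$ have symbol $m(\xi_1+s_k\xi_2,\xi_2)$, and let $S=K^{-1}\sum_kS_k$. The frequencies on $\mathcal C$ are the points $(\xi_1,j/Q)$ with $j\in\Z$, and
$$\widehat{S_kf}(\xi_1,j/Q)=m(\xi_1+kj\omega,j/Q)\sum_l\widehat D(l)\widehat F(\xi_1-l\omega,j/Q).$$
A nonzero term must have $|j|<QR$, $|\xi_1-l\omega|<R$ and $|\xi_1+kj\omega|<R$. Since $\omega>2R$, this forces $l=-kj$, and then $\widehat D(l)=1$. Therefore
\begin{equation}\label{shear}
S_kf(t,x)=G^\sharp(t,x-s_kt).
\end{equation}

\medskip
{\it Step 2: The lower bound.} Let $E_k\subset\mathcal C$ be the image of $E$ under $(t,x)\mapsto(t,x+s_kt)$. Then $|E_k|=|E|$. By \eqref{shear} and the decay of $G$, we have $|S_kf|>3\lambda/4$ on $E_k$ once $Q\ge C_*$.

The function $|G^\sharp(t,x)|$ is bounded by a $Q$-periodic function of $x$ alone whose mean is $C_*/Q$. For $k'\ne k$, the map $t\mapsto(s_k-s_{k'})t$ winds around $\R/Q\Z$ with period at most one. Integrating first in $t$, we obtain
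$$\int_{E_k}|S_{k'}f|\le\int_{-R}^R\int_{-R}^R|G^\sharp(t,x+(s_k-s_{k'})t)|\,dt\,dx\le\frac{C_*}Q.$$
Choose $Q=C_*K$ with a sufficiently large constant. Then $\sum_{k'\ne k}|S_{k'}f|\le\lambda/4$ on a subset $E_k'$ of $E_k$ with $|E_k'|\ge|E|/2$. The sets $E_k'$ are disjoint, and $|Sf|>\lambda/(2K)$ on their union. Hence
$$\|Sf\|_{L^{1,\infty}(\mathcal C)}>A/4,\qquad\|f\|_{L^1(\mathcal C)}\le4.$$

To return to $\R^2$, fix a Schwartz function $\chi\ge\one_{[0,1]}$ with compactly supported Fourier transform, and put $f_L(t,x)=\chi(x/L)f(t,x)$. For $L\ge Q$ we have $\|f_L\|_1\lesssim L/Q$. The function $f$ has finitely many frequencies in $x$, and the symbol of $S$ is bounded and continuous off the origin. By Plancherel's theorem and dominated convergence,
$$\|Sf_L-\chi(x/L)Sf\|_{L^2(\R^2)}^2=o(L)\qquad(L\to\infty).$$
It follows that the weak type norm of $S$ on $\R^2$ is $\gtrsim A$.

\medskip
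{\it Step 3: The size of the kernel.} Put $\Gamma=K\omega Q=C_*K^2$. A dilation in $x$ conjugates $S$ to $\pi^{-1}T_{\Omega_w}$, where
$$w(s)=\frac1K\sum_{k=0}^{K-1}\Gamma\,w_0\big(\Gamma(s-k/K)\big).$$
So $\W(\Omega_w)\gtrsim A$. The summands have disjoint supports in $[-1,1]$. Since $w$ is a convex combination of translated and dilated copies of $\rho$, we have $\|\Omega_w\|_{H^1}\lesssim1$.

If an interval $I$ has length at least $1/K$, then $\int_I|w|\le3|I|$. If $|I|<1/K$, then
$$\int_I|w|\le\min\Big\{\frac3K,\frac{\Gamma\|w_0\|_\infty|I|}K\Big\}\le C_*|I|^{1/2}\le\frac{C_*}{\log K}|I|^{1/2}\log\frac{20}{|I|}.$$
For large $K$, therefore, $\|\Omega_w\|_X\lesssim1$ with a constant independent of $A$.

The sets $\{\W\le n\}$ are closed in $X$, and $\W(\Omega-\Omega')\le2\W(\Omega)+2\W(\Omega')$. If these sets covered $X$, Baire's theorem would make $\W$ bounded on the unit ball, contrary to what we have just proved. Hence $\W(\Omega)=\infty$ for some $\Omega\in X$. Summing over the arcs on which $|\langle\theta,\xi\rangle|$ is comparable to $2^{-j}$ gives \eqref{power}. This proves the theorem for $d=2$.

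\medskip
{\it Step 4: Higher dimensions.} Let $d\ge3$. Fix a smooth radial $\psi\ge0$ of integral one, supported in $\{|v|<1/2\}\subset\R^{d-2}$. Define $\Omega_d$ on $\Sp^{d-1}$ by
$$\Omega_d\Big(\frac{(\theta,v)}{\sqrt{1+|v|^2}}\Big)=(1+|v|^2)^{d/2}\,\Omega(\theta)\psi(v),\qquad\theta\in\Sp^1,\ v\in\R^{d-2},$$
so that $\Omega_d\,d\sigma=\Omega(\theta)\psi(v)\,d\theta\,dv$. By \cite[Lemma 2.2]{ZJ}, $\Omega_d$ is a real odd element of $H^1(\Sp^{d-1})$, and $\W(\Omega_d)\ge c_d\W(\Omega)=\infty$.

For a unit vector $\xi=(\xi',\xi'')\in\R^2\times\R^{d-2}$, the integral in \eqref{power} is at most a constant times
$$\iint|\Omega(\theta)|\,\psi(v)\,|\langle\theta,\xi'\rangle+\langle v,\xi''\rangle|^{-\gamma}\,d\theta\,dv.$$
If $|\xi''|\ge1/2$, the integral in $v$ is uniformly bounded. Otherwise $|\xi'|\ge\sqrt3/2$ and $|\langle v,\xi''\rangle|\le1/4$. For each $v$ and $r>0$, the set of $\theta$ with $|\langle\theta,\xi'\rangle+\langle v,\xi''\rangle|<r$ is then covered by two arcs of length $O(r)$. Since $\Omega\in X$ and $\gamma<1/2$, the integral in $\theta$ is uniformly bounded. This proves \eqref{power}. \qed

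\end{document}
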